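\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ex}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A local limit theorem for the gossip process\\ on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Aldous's gossip process, news passes between neighbouring sites of a discrete torus after exponential
waiting times, and occasionally to a site chosen at random. The published limit theorems concern an
idealization in which the local spread is deterministic, and describe the cumulative proportion informed.
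We treat the lattice process itself, in every dimension $d\ge2$. We show that both the proportion informed and
the instantaneous incidence follow deterministic curves, uniformly in time, after a single random time shift.
Without long range transmissions, the same argument gives a strong law of large numbers for the perimeter of the
Eden--Richardson cluster in every dimension. The main step is to show that, on any graph of polynomial growth,
the distribution of a long passage time is almost unchanged by a bounded translation.
\end{abstract}

\paragraph{MSC subject classification.} 60K35; 60F15, 92D30.

\section{Introduction}\label{intro}

Aldous~(2013) proposed the following model for the way in which news travels through a spatially
structured population. Individuals occupy the $L$ sites of a large discrete torus. An informed individual
passes the news to each neighbour at constant rate and, at a much smaller rate, to an individual chosen at
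random from the whole population. Each long range transmission starts a new cluster, which grows as in first
passage percolation. In epidemiological terms, this is an SI epidemic with local and global contacts.

The rigorous theory has been developed for an idealization, in which the torus is continuous and the clusters
are balls growing at constant speed. Let $L_t$ be the size of the informed set at time~$t$. For the idealized
process in two dimensions, Chatterjee \& Durrett~(2011) proved that
\begin{equation}\label{rough1}
   L_t/L \ \approx\ \ell(\lambda t-\log\Lambda+U),
\end{equation}
where $\ell$ is a fixed function, $\lambda$ and $\Lambda$ are scale parameters, and $U$ is a random shift.
Barbour \& Reinert~(2013), cited below as [BR], extended \eqref{rough1} to homogeneous manifolds of any
dimension, and identified $\ell$ and~$U$ in terms of a branching process. Barbour \& R\"ollin~(2018) showed that
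the error made in predicting $L_t$ from an early observation is approximately normal. The lattice process was
left open by Chatterjee \& Durrett, who named the fluctuations of the local growth as the main obstacle.

There is a second gap between \eqref{rough1} and what one would like to know. The quantity watched during an
outbreak is the \emph{incidence}~$I_t$, the rate at which new cases appear. Aldous's own analysis also depends on
the number of individuals informed in a time interval of bounded length, which he evaluates heuristically
by differentiating a limiting curve. This is not justified by~\eqref{rough1}. The time scale $1/\lambda$ is a
power of~$L$, whereas neighbours communicate in a time of order one, and the incidence could oscillate on any scale
in between. Our main result is that \eqref{rough1} holds for the lattice process, and that it can be differentiated:
\begin{equation}\label{rough2}
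   I_t/(\lambda L)\ \approx\ \ell'(\lambda t-\log\Lambda+U),\qquad\mbox{uniformly in } t.
\end{equation}

The problem is already present for a single cluster in~$\Z^d$, the growth model of Eden~(1961) and
Richardson~(1973), whose incidence is its perimeter. Leyvraz~(1985), Bouch~(2015) and Damron, Hanson \&
Lam~(2018) showed that the perimeter is of surface order on average, or at most times. The last of these papers
gives the bound $t^{d-1}(\log t)^C$ at all large times~$t$, under an unproved curvature hypothesis on the limit
shape. Manin, Rold\'an \& Schweinhart~(2023) record even the order of magnitude at a given large time as a
conjecture. We obtain the exact almost sure asymptotics, in every dimension, with no hypothesis on the shape.

The proof has two parts. One descends from macroscopic time intervals to long but bounded ones. In a time~$s$,
the informed set grows approximately to its parallel set at distance~$s$. By an observation of Kneser~(1951), the
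derivative of the volume of a parallel set, divided by~$s^{d-1}$, is non-increasing. The average incidence over
an interval of length~$w$ is therefore bounded above by the average over the preceding interval of length~$2w$,
and below by that over the following one, up to errors that are summable over dyadic~$w$.

This leaves open the possibility that the clusters grow layer by layer, so that the incidence oscillates with a
bounded period. To exclude it, we need the distribution of a passage time to be smooth on bounded scales. In the
plane, one could use the observation of Pemantle \& Peres~(1994) that the times between successive additions to a
cluster have variances with a divergent sum. For $d\ge3$ the sum converges, and a different idea is needed. We condition on
the geodesic and on all weights off it, which leaves a log-concave distribution on a polyhedron. If the density of the
passage time rose steeply, then moving weight along the geodesic would produce more piecewise
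geodesic paths than a graph of polynomial growth can contain. This is the principal step of the paper, and is
carried out in Section~\ref{smooth}.

\subsection{Detailed formulation}

Fix $d\ge2$. Give the edges of the torus $(\Z/N\Z)^d$ independent standard exponential weights, and let
$D(x,y)$ be the least total weight of a path from $x$ to~$y$; a path attaining it is a \emph{geodesic}. We use the
same notation on other graphs, and write $\partial A$ for the set of edges with exactly one end in~$A$.
On~$\Z^d$, let $B_t:=\{x\colon D(0,x)\le t\}$. By the shape theorem (Richardson 1973, Cox \& Durrett 1981),
there is a norm $\|\cdot\|$ on~$\re^d$ such that $D(0,x)/\|x\|\to1$ a.s.\ as $\|x\|\to\infty$. Let $\cK$ be its
unit ball and $\nu$ the volume of~$\cK$. We also write $\|x-y\|$ for the induced distance on the
real torus $\cC:=\re^d/N\Z^d$, and $\|x-A\|$ for the distance to a set.

Let $L:=N^d$, and let $\rho$ be the rate at which an informed individual makes long range transmissions. The
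gossip process $(\cL_t,\,t\ge0)$ is the Markov process on subsets of $(\Z/N\Z)^d$, with $\cL_0=\{0\}$ and
$L_t:=|\cL_t|$, in which an uninformed site with $k$ informed neighbours becomes informed at rate $k+\rho L_t/L$.
The incidence is the total jump rate,
\[
    I_t\ :=\ |\partial\cL_t|+\rho L_t(1-L_t/L).
\]
To construct the process, let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit rate Poisson process, and let
$P_1,P_2,\ldots$ be uniform on~$\cC$, all independent of each other and of the weights. Put $\tau_0:=0$ and
$P_0:=0$, let $[P]$ denote the site obtained by rounding the coordinates of~$P$, and define recursively
\begin{equation}\label{construction}
   \cL_t:=\bigcup_{j\ge0}\{x\colon \tau_j+D([P_j],x)\le t\},\qquad \rho\int_0^{\tau_j}L_r\,dr=\Gamma_j\quad(j\ge1).
\end{equation}

Following Chatterjee \& Durrett, we take $\rho=\rho_0N^{-\alpha}$, with $\rho_0>0$ and $0<\alpha<d+1$. These are
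the exponents for which many long range transmissions occur before everyone is informed. Define
\[
    \lambda:=(d!\,\rho\nu)^{1/(d+1)},\qquad \Lambda:=L\lambda^d/\nu,\qquad \hat c_d:=d!/(d+1).
\]
Let $u_0=0<u_1<\cdots$ be the birth times of the Crump--Mode--Jagers process in which individuals of age~$s$
give birth at rate $s^d/d!$, and set
\[
   W:=\lim_{u\to\infty}e^{-u}\sum_{j\colon u_j\le u}\ \sum_{l=0}^d\frac{(u-u_j)^l}{l!},\qquad
   \ell(u):=1-\ex\exp\{-e^uW\}.
\]
The martingale limit $W$ is positive and has mean one. The function $\ell$ is strictly increasing, and $\ell'$
and~$\ell''$ are bounded.

\begin{theorem}\label{main}
Let $d\ge2$ and $0<\alpha<d+1$. There are random variables $U_N$, converging in distribution to
$\log(\hat c_dW)$, such that both
\[
   \sup_{t\ge0}\Bigl|\frac{L_t}{L}-\ell(\lambda t-\log\Lambda+U_N)\Bigr|
   \quad\mbox{and}\quad
   \sup_{t\ge0}\Bigl|\frac{I_t}{\lambda L}-\ell'(\lambda t-\log\Lambda+U_N)\Bigr|
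\]
converge to zero in probability as $N\to\infty$.
\end{theorem}

The first statement is deduced from [BR] by a coupling; the substance lies in the second. Its counterpart for a
single cluster is as follows.

\begin{theorem}\label{eden}
For every $d\ge2$,
\[
     \lim_{t\to\infty}\ t^{-(d-1)}|\partial B_t|\ =\ d\nu\qquad\mbox{a.s.}
\]
Equivalently, the bond Eden cluster with $n$ sites has $(d\nu^{1/d}+o(1))\,n^{(d-1)/d}$ boundary edges,
a.s.\ as $n\to\infty$.
\end{theorem}

Both theorems rest on the following smoothness property, which needs no symmetry of the graph.

\begin{theorem}\label{shift}
Let $G$ be a connected graph in which no ball of radius~$r$, in the graph distance, has more than $(2r+1)^d$
vertices, and give its edges independent standard exponential weights. For any $\theta,p>0$, there is an
$n_0=n_0(d,\theta,p)$ such that, if the vertex $x$ is at graph distance $n\ge n_0$ from the non-empty set~$A$, then
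\begin{equation}\label{shift-ineq}
     \pr[D(x,A)\in E+h]\ \le\ e^{\theta}\,\pr[D(x,A)\in E]+n^{-p}
\end{equation}
for all Borel sets $E\subset\re$ and all $0\le h\le1$.
\end{theorem}

In particular, the total variation distance between the laws of $D(x,A)$ and $D(x,A)+h$ tends to zero
as $n\to\infty$. It is important below that the additive error in~\eqref{shift-ineq} is small enough to be summed over~$x$.

The exponential distribution of the weights is used throughout; for integer valued weights, the growth of a cluster
really is periodic. We do not obtain useful rates of convergence in Theorems \ref{main} and~\ref{eden}, and we do
not treat the site version of the Eden model.

\section{The passage time distribution}\label{smooth}

In this section, we prove Theorem~\ref{shift}, with $e^{2\theta}$ in place of~$e^\theta$, for a fixed
$\theta\in(0,1]$. Constants depend only on $d$ and~$\theta$, $n$ is taken to be large, and $o(1)$ terms tend to
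zero as $n\to\infty$, uniformly in everything except $d$ and~$\theta$.

Given the geodesic and the weights off it, the passage time~$T$ has a log-concave density. We have to show that
the part of its lower tail on which the logarithmic slope exceeds $2\theta$ carries very little probability.
By Lemma~\ref{tilt}, it is enough to find an event that is very unlikely, but that becomes reasonably likely when the
distribution is tilted by~$e^{-\theta T}$. The event is that many blocks of the geodesic are `loose':
their weights are lower than is typical, and yet there is room to raise many of them. Lemmas \ref{eligible}
and~\ref{looseQ} show that loose blocks are common under the tilted distribution, and Lemma~\ref{loosemu} shows
that they are rare without the tilt.

The ingredients have precedents. Modifying the weights along a geodesic goes back to van den Berg \&
Kesten~(1993), and counting paths by their skeletons is used by Kesten~(1993) and Alexander~(1997). The use of a
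divergent sum over scales is in the spirit of Mermin--Wagner arguments.

\subsection{The weights on the geodesic}

The degrees in~$G$ are less than $3^d$, and a sum of $k$ standard exponentials is at most $ak$ with probability at
most $(ea)^k$. Hence, with $a:=e^{-2}3^{-d}$,
\begin{equation}\label{light}
  \pr[\mbox{some self-avoiding path of $k$ edges from a given vertex has weight}\le ak]\le e^{-k}.
\end{equation}
In particular, geodesics exist; they are a.s.\ unique.

Let $\gamma=(\gamma_0,\ldots,\gamma_M)$ be a self-avoiding path from~$x$ that meets $A$ only in~$\gamma_M$, so
that $M\ge n$. Fix the weights of all edges not on~$\gamma$. Number the edges of~$\gamma$ from $1$ to~$M$, let
$\omega\in\re_+^M$ denote their weights, and let $T=T(\omega)$ be the total. For an interval
$I=\{i+1,\ldots,j\}$, write $\omega(I):=\sum_{e\in I}\omega_e$. Let $c_I\in(0,\infty]$ be the least weight of a path
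that uses no edge of~$\gamma$ and leads from $\gamma_i$ to~$\gamma_j$ or, if $j=M$, from $\gamma_i$ to~$A$. Define
\[
     \cP\ :=\ \{\omega\in\re_+^M\colon\ \omega(I)\le c_I\mbox{ for all intervals }I\}.
\]
This set is convex, and is closed under decreasing any coordinate towards zero. Say that $I$ is \emph{sound} if the
corresponding piece of~$\gamma$ is a geodesic between its end points when all the other edges of~$\gamma$ are given
weight zero. This depends on $\omega$ only through its restriction to~$I$, and a sound piece is a geodesic
whatever the other weights on~$\gamma$ may be.

\begin{lemma}\label{polyhedron}
The path $\gamma$ is a geodesic from $x$ to~$A$ if and only if $\omega\in\cP$. In that case, every interval is sound.
\end{lemma}

\begin{proof}
If a constraint fails, then the corresponding detour improves on~$\gamma$. Conversely, let $\omega\in\cP$. Put
$\psi(\gamma_i):=\omega_1+\cdots+\omega_i$, and $\psi:=T$ on~$A$. Any path from a vertex of~$\gamma$ to
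$\gamma\cup A$ splits into edges of~$\gamma$ and pieces that use no edge of~$\gamma$. Along each of these, $\psi$
increases by at most the weight. So every path from $x$ to~$A$ has weight at least~$T$. For $I=\{i+1,\ldots,j\}$,
apply the same argument to $\psi$ truncated to $[\psi(\gamma_i),\psi(\gamma_j)]$, which does not change along edges
of~$\gamma$ outside~$I$.
\end{proof}

Let $\mu$ denote product standard exponential measure, on whichever coordinates are being considered. By
Lemma~\ref{polyhedron}, given that $\gamma$ is the geodesic and given the weights off~$\gamma$, the vector $\omega$ has
distribution $\mu(\cdot\,|\,\cP)$. Marginals of log-concave densities are log-concave (Pr\'ekopa 1973), so $T$ then
has a log-concave density~$q$. Let $F$ be its distribution function, and let $s^*$ be a mode of $q(s)e^{-2\theta s}$.
This function is non-decreasing to the left of~$s^*$ and non-increasing to the right. Thus
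$q(s+h)\le e^{2\theta}q(s)$ for $s>s^*$ and $0\le h\le1$, and, taking expectations,
\begin{equation}\label{reduction}
    \pr[D(x,A)\in E+h]\ \le\ e^{2\theta}\,\pr[D(x,A)\in E]+\ex F(s^*+1).
\end{equation}
It remains to bound the last term. Let $Q$ be the probability measure on~$\cP$ whose density is proportional to
$e^{-(1+\theta)T}$.

\begin{lemma}\label{tilt}
Suppose that $s^*>aM/2$. Then $\ex_QT\ge aM/3$ and, for any Borel set ${\mathcal E}\subset\cP$,
\[
      \mu(\cP)\,F(s^*+1)\,Q({\mathcal E})^2\ \le\ 4e^{2/a}\mu({\mathcal E}).
\]
\end{lemma}

\begin{proof}
Under $Q$, the density of~$T$ is proportional to $\{q(s)e^{-2\theta s}\}e^{\theta s}$. Hence
$Q[T\le s^*-z]\le e^{-\theta z}$ for $z\ge0$, and $\ex_QT\ge s^*-1/\theta\ge aM/3$. The density of $Q$ with
respect to $\mu(\cdot\,|\,\cP)$ is at most $e^{\theta(s^*-T)}/F(s^*)$, so that
\[
     Q({\mathcal E})\ \le\ e^{-\theta z}+e^{\theta z}\mu({\mathcal E}\,|\,\cP)/F(s^*).
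\]
Taking $e^{-\theta z}=Q({\mathcal E})/2$ gives $F(s^*)Q({\mathcal E})^2\le4\mu({\mathcal E}\,|\,\cP)$. Finally,
multiplication by $\kappa:=s^*/(s^*+1)$ maps $\cP\cap\{T\le s^*+1\}$ into $\cP\cap\{T\le s^*\}$, and multiplies
$\mu$-measure by at least~$\kappa^M$. So $F(s^*+1)\le\kappa^{-M}F(s^*)\le e^{2/a}F(s^*)$.
\end{proof}

We next measure how strongly each constraint acts. Let $\pi_I$ be $|I|^{-1/2}$ times the surface integral of the
density of~$Q$ over the face $\cP\cap\{\omega(I)=c_I\}$. Constraints with $c_I=\infty$ are omitted from all sums. Write
${\bf1}_e$ for the $e$-th coordinate vector.

\begin{lemma}\label{pressure}
We have $\sum_Ic_I\pi_I\le M$. Furthermore, for any $v,m>0$ and $e\ne f$, the $Q$-probability that
$\omega+v({\bf1}_e-{\bf1}_f)$ is non-negative and satisfies all constraints with $|I|\le m$, but is not in~$\cP$, is at most
\[
       v\sum_{I\colon |I|>m,\ e\in I,\ f\notin I}\pi_I .
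\]
\end{lemma}

\begin{proof}
Apply the divergence theorem on~$\cP$ to the vector field $\omega e^{-(1+\theta)T}$. There is no flux through the
coordinate hyperplanes, and we obtain $\sum_Ic_I\pi_I=M-(1+\theta)\ex_QT$.

For the second statement, put $u:=v({\bf1}_e-{\bf1}_f)$. On the event in question, the segment from $\omega$ to
$\omega+u$ leaves $\cP$ through a face with $|I|>m$ and $u(I)>0$, by convexity; and $u(I)>0$ means that $e\in I$ and
$f\notin I$. Thus $\omega$ lies in the cylinder swept out when this face is translated by~$-u$. Since $T$ is constant
in the direction~$u$, the cylinder has $Q$-measure at most $v\pi_I$.
\end{proof}

\subsection{Moving weight along the geodesic}\label{moving}

Throughout this subsection, we suppose that
\begin{equation}\label{regular}
     s^*>aM/2,\qquad\mbox{and}\qquad c_I\ge a|I|\ \mbox{ whenever }\ |I|\ge\log^2M.
\end{equation}
We first choose a scale at which the constraints are weak. Let $b_k:=(k!)^3$, and call $k$ \emph{admissible} if
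$b_{k-1}\ge\log^2M$ and $b_k\le\sqrt M$. Put
\[
      \beta_k\ :=\ \frac1M\sum_{|I|>b_{k-1}}\min\{|I|,b_k\}\,\pi_I .
\]
For each $I$, we have $\sum_{k\colon b_{k-1}<|I|}\min\{|I|,b_k\}\le3|I|$. Hence, by \eqref{regular} and
Lemma~\ref{pressure}, the sum of the $\beta_k$ over admissible~$k$ is at most $3/a$. On the other hand,
$\log b_k\le3k\log k$, and every $k$ between $\log\log M$ and $\sqrt{\log M}$ is admissible. So the sum of
$1/\log b_k$ over admissible~$k$ tends to infinity with~$M$, and there is an admissible $k$ for which
\begin{equation}\label{weak}
       \beta_k\log b_k\ =\ o(1).
\end{equation}
Fix such a $k$, and set
\[
   m:=b_{k-1},\quad b:=b_k,\quad J:=b/m=k^3,\quad K:=\lceil C_0\log b\rceil,\quad v:=a/6,\quad \delta:=a^2/720,
\]
where the constant $C_0$ is chosen in Section~\ref{count}. Note that $J\to\infty$ and $K^2=o(J)$. Constraints with
$|I|\le m$ are called \emph{short}.

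Divide $\{1,\ldots,M\}$ into consecutive \emph{blocks} of length~$b$, the last perhaps incomplete. For a block~$B$, let
$\cP_B$ be the set of weight vectors on~$B$ for which $B$ can be cut into at most two sound intervals. By
Lemma~\ref{polyhedron}, $\cP\subset\prod_B\cP_B$.

Take a residue class modulo~$m$, to be chosen in Lemma~\ref{eligible}. A complete block contains $J$ edges of this
class, and we \emph{mark} all but the first and the last of them. A short constraint then involves at most one marked
edge and, if it involves one, lies within a block.

The following definitions apply to any vector of weights on a complete block~$B$. An edge~$e$ is \emph{high} if
$\lfloor\omega_e/v\rfloor$ is odd, and \emph{low} otherwise. The \emph{frame} is the vector obtained by subtracting
$v$ from the weight of every high marked edge. Thus the weights are specified by the frame and by the set of high marked edges.
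A marked edge is \emph{free} if adding $v$ to it in the frame violates no short constraint involving it. Let $g$ be
half the number of free edges, rounded down, and let $H_1$ and $H_2$ consist of the first $g$ and the last $g$ of them.
These sets are determined by the frame. Let $y_i$ be the number of high edges in~$H_i$, and define
\[
      p_0:=\frac1{1+e^{(1+\theta)v}}\ <\ p_1:=\frac1{1+e^{(1+\theta/2)v}}\ <\ \frac12 .
\]
The block is \emph{eligible} if
\[
      y_1+y_2\ge\delta J\qquad\mbox{and}\qquad \max\{y_1,y_2\}\le p_1g .
\]
In that case, let $H$ be whichever of $H_1$ and $H_2$ has fewer high edges, taking $H_1$ if there is a tie, and
let $H'$ be the other. Writing $y\le y'$ for their numbers of high edges, we have
\begin{equation}\label{plenty}
        y'\ge\delta J/2\qquad\mbox{and}\qquad g-y\ge\delta J/2 .
\end{equation}
An eligible block is \emph{loose} if, for at least half of the sets of $K$ low edges in~$H$, adding $v$ to the weights
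of these $K$ edges gives a vector in~$\cP_B$.

\begin{lemma}\label{eligible}
The residue class can be chosen so that the expected number of eligible blocks under~$Q$ is at least
$(2\delta-o(1))M/b$.
\end{lemma}

\begin{proof}
Under $Q$, given the other coordinates, $\omega_e$ is an exponential variable of rate $1+\theta$, conditioned to
lie below some level. It thus has a non-increasing density, and $\ex_Q\omega_e^2\le2$. By Lemma~\ref{tilt} and the
Cauchy--Schwarz inequality,
\[
     aM/3\ \le\ vM+\Bigl(2M\sum_eQ[\omega_e\ge v]\Bigr)^{1/2}.
\]
Since the density is non-increasing, $Q[e\mbox{ is high}]\ge\frac12Q[\omega_e\ge v]$. So the expected number of high edges is
at least $a^2M/144=5\delta M$. All but $o(M)$ edges are marked for one of the $m$ residue classes. Hence, for some
class, the expected number of high marked edges is at least $4\delta JM/b$. There are at most $M/b$ complete blocks, each with at most
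$J$ marked edges, and so the expected number of blocks having at least $2\delta J$ high marked edges is at least $2\delta M/b$.

If $\omega\in\cP$, then every high marked edge is free. So such a block has $y_1+y_2\ge\delta J$ and $g\ge\delta J-1$.
Given the frame of a block and the weights outside it, the states of its marked edges under~$Q$ are those of independent
trials, each high with probability~$p_0$, conditioned on the decreasing event $\{\omega\in\cP\}$. By the
inequalities of Harris and Hoeffding, the conditional probability that $y_i>p_1g$ is at most $\exp\{-2(p_1-p_0)^2g\}$,
which is $o(1)$ when $g\ge\delta J-1$.
\end{proof}

\begin{lemma}\label{looseQ}
Under $Q$, the expected number of blocks that are eligible but not loose is $o(M/b)$.
\end{lemma}

\begin{proof}
Fix a block $B$, and let $\omega^{(0)}$ have distribution~$Q$. If $B$ is eligible, make $K$ steps, keeping $H$ and
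$H'$ fixed. At step~$j$, choose a low edge $e\in H$ and a high edge $f\in H'$ uniformly at random, and put
$\omega^{(j)}:=\omega^{(j-1)}+v({\bf1}_e-{\bf1}_f)$. The steps preserve the frame, the total~$T$, non-negativity and the
short constraints.

Suppose that $\omega^{(K)}\in\cP$, and cut $B$ between $H_1$ and~$H_2$. By Lemma~\ref{polyhedron}, the part containing $H$ is
sound with the weights~$\omega^{(K)}$, and the other part is sound with the weights~$\omega^{(0)}$. So raising the $K$ chosen edges
of~$H$, \emph{without} lowering those of~$H'$, gives a vector in~$\cP_B$. The chosen edges form a uniformly distributed set of $K$
low edges of~$H$. Therefore, if $B$ is eligible but not loose, the sequence leaves $\cP$ with conditional probability at least~$1/2$.

We claim that, for $j<K$ and any Borel set ${\mathcal E}\subset\cP$,
\begin{equation}\label{dominate}
       \pr[B\mbox{ is eligible for }\omega^{(0)},\ \omega^{(j)}\in{\mathcal E}]\ \le\ 4Q({\mathcal E}).
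\end{equation}
Condition on the frame and on all weights outside $H_1\cup H_2$. Then $Q$ gives equal mass to all configurations in~$\cP$ having
the same value of $y_1+y_2$. By symmetry, $j$ steps take counting measure on \emph{all} configurations with counts $(y,y')$,
whether in $\cP$ or not, to a multiple of counting measure on those with counts $(y+j,y'-j)$. Since $y\le y'$, the multiple is
\[
   \frac{\binom gy\binom g{y'}}{\binom g{y+j}\binom g{y'-j}}
   \ =\ \prod_{i=1}^j\frac{(y+i)(g-y'+i)}{(y'-i+1)(g-y-i+1)}
   \ \le\ \Bigl(\frac{y'+K}{y'-K}\cdot\frac{g-y+K}{g-y-K}\Bigr)^K .
\]
This is at most $2$, by \eqref{plenty} and because $K^2=o(J)$. Given the final counts, there are at most two possibilities for
the initial counts, according as $H=H_1$ or $H=H_2$. This proves~\eqref{dominate}.

By \eqref{plenty}, a given pair $(e,f)$ is chosen at a given step with conditional probability at most $CJ^{-2}$. Considering
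the first step at which the sequence leaves~$\cP$, and using \eqref{dominate} and Lemma~\ref{pressure}, we obtain
\[
   Q[B\mbox{ is eligible but not loose}]\ \le\ \frac{CK}{J^2}\sum_{e,f}\ \sum_{I\colon|I|>m,\ e\in I,\ f\notin I}\pi_I,
\]
where $e$ and $f$ range over the marked edges of~$B$. For a given $I$ with $|I|>m$, at most two blocks have marked edges both inside
and outside~$I$, and each contributes at most $J\min\{2|I|/m,J\}$ pairs. The sum over all blocks is thus at most
$CK\beta_kM/b$, which is $o(M/b)$ by~\eqref{weak}.
\end{proof}

\begin{lemma}\label{loosemu}
For each complete block $B$, we have $\mu[B\mbox{ is loose}]\le4e^{-\theta vK/4}\mu(\cP_B)$.
\end{lemma}

\begin{proof}
Fix $i\in\{1,2\}$, the frame, and the states of the marked edges outside~$H_i$. Under $\mu$, a configuration with $y$ high edges
in~$H_i$ then has probability proportional to $e^{-vy}$. Among these configurations, let $N_y$ be the number that are loose with $H=H_i$,
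and $N'_y$ the number that belong to~$\cP_B$. Counting pairs of configurations that differ by raising $K$ edges gives
\[
     \frac12\binom{g-y}KN_y\ \le\ \binom{y+K}KN'_{y+K}.
\]
If $N_y>0$, then $y/(g-y)\le e^{-(1+\theta/2)v}$, and $K=o(g-y)$ by~\eqref{plenty}. Hence
$(y+K)/(g-y-K)\le e^{-(1+\theta/4)v}$, and
\[
     N_ye^{-vy}\ \le\ 2e^{-\theta vK/4}\,N'_{y+K}e^{-v(y+K)}.
\]
Sum over $y$, average over what was fixed, and add the results for $i=1,2$.
\end{proof}

\subsection{Counting piecewise geodesic paths}\label{count}

\begin{proof}[Proof of Theorem~\ref{shift}]
We bound $\ex F(s^*+1)$ in~\eqref{reduction}. If $s^*\le aM/2$, then $F(s^*+1)\le F(aM)$. By \eqref{light}, this case
contributes at most $\sum_{M\ge n}e^{-M}$. If the second condition in~\eqref{regular} fails, then the geodesic contains a path
of $k\ge\log^2M$ edges with weight less than~$ak$. This has probability at most $2\sum_{M\ge n}(2M+1)^de^{-\log^2M}$. Both
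bounds decay faster than any power of~$n$.

Now suppose that \eqref{regular} holds, and let ${\mathcal E}$ be the set of $\omega\in\cP$ for which at least $\delta M/b$
blocks are loose. By Lemmas \ref{eligible} and~\ref{looseQ}, the expected number of loose blocks under~$Q$ is at least
$3\delta M/(2b)$, and so $Q({\mathcal E})\ge\delta/2$. Whether a block is loose depends only on the weights in that block, and
$\mu$ is a product measure. Hence Lemmas \ref{tilt} and~\ref{loosemu} give
\begin{equation}\label{per-path}
    \mu(\cP)F(s^*+1)\ \le\ C\mu({\mathcal E})\ \le\ C\,2^{M/b}\bigl(4e^{-\theta vK/4}\bigr)^{\delta M/b}\prod_B\mu(\cP_B).
\end{equation}
The remaining contribution to $\ex F(s^*+1)$ is obtained by integrating the left hand side over the weights off~$\gamma$ for which
\eqref{regular} holds, and summing over~$\gamma$.

For fixed $M$ and~$b$, the sum over~$\gamma$ of $\ex\prod_B\mu(\cP_B)$ is at most the expected number of self-avoiding paths of $M$ edges
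from~$x$ in which every block consists of at most two geodesics. Since geodesics are unique, such a path is determined by
the cut point and the end point of each block. By the growth condition, there are at most $(2b+1)^{2d\lceil M/b\rceil}$ such paths.
Choose $C_0=C_0(d,\theta)$ so large that
\[
    2^{M/b}\bigl(4e^{-\theta vK/4}\bigr)^{\delta M/b}(2b+1)^{2d\lceil M/b\rceil}\ \le\ e^{-M/b}
    \qquad\mbox{for }2\le b\le M .
\]
The scale in~\eqref{per-path} depends on the weights off~$\gamma$, so we sum over all admissible~$k$. There are at most $M$ of them, and
each has $b\le\sqrt M$. The total is at most $C\sum_{M\ge n}Me^{-\sqrt M}$, and the theorem follows.
\end{proof}

\section{The local limit theorem}\label{local}

We begin with the first statement of Theorem~\ref{main}, in Lemma~\ref{curve}. The rest of the section shows that the incidence
can be read off from the slopes of $L_t$ over macroscopic intervals. Lemma~\ref{halve} compares slopes at two consecutive
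dyadic scales. In Lemma~\ref{descent}, it is applied to the process itself down to a small power of~$N$, and to a conditional mean
from there down to a constant. Lemma~\ref{concentration} joins the two ranges, and Theorem~\ref{shift} then gives the final step,
in Theorem~\ref{tauber}.

We treat two cases together. Either $\rho=\rho_0N^{-\alpha}$ and $R:=1/\lambda\asymp N^{\alpha/(d+1)}$, or $\rho=0$ and $R:=N$. The
natural scale of the incidence is $S:=L/R$, and $S\ge R$ for large~$N$. We put $\cL_t:=\emptyset$ for $t<0$. A quantity is \emph{negligible} if it is
$O(N^{-p})$ for every~$p$, and an event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible
probability. Our bounds are uniform in the parameters, so that polynomially many such events can be intersected. For instance, w.o.p.,
\begin{equation}\label{basic}
   \parbox{0.84\textwidth}{all weights are at most $\log^2N$, and every interval of length~$r$ before time $2N^2$ contains at most
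   $C(\rho Lr+\log^2N)$ of the~$\tau_j$.}
\end{equation}
On this event, everyone is informed by time $dN\log^2N$.

The accuracy of the shape theorem at scale~$s$ near the site~$y$ is measured by
\[
   X_y(s)\ :=\ \bigl|\bigl\{x\colon \min\{D(y,x),\|x-y\|\}\le2s,\ \bigl|D(y,x)-\|x-y\|\bigr|>s^{3/5}\bigr\}\bigr| .
\]
By Lemma~\ref{shape} in the Appendix, $\ex X_y(s)\le C\exp\{-cs^{1/10}\}$ for $C\le s\le cN$. So, if $s$ is also at least a fixed positive power of~$N$,
then w.o.p.\ $X_y(s)=0$ for all~$y$.

\subsection{Comparison with the idealized process}

For a sequence of times $\sigma=(\sigma_j,\,j\ge0)$, let $V^\sigma(t)$ be the volume of
$\bigcup_j\{x\in\cC\colon\sigma_j+\|x-P_j\|\le t\}$. The idealized process with rate~$\rho$ is obtained by taking $\sigma_0=0$ and
$\rho\int_0^{\sigma_j}V^\sigma(r)\,dr=\Gamma_j$. The space $\cC$ is homogeneous and geodesic, and its balls of radius $s\le cN$ have volume
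exactly~$\nu s^d$. Thus Theorem~3.2 of [BR] applies. It shows that, if $\Lambda\to\infty$, there are random variables~$U$, converging
in distribution to $\log(\hat c_dW)$, such that
\begin{equation}\label{BR}
     \sup_t|V^\sigma(t)/L-\ell(\lambda t-\log\Lambda+U)|\ \to\ 0\quad\mbox{in probability}.
\end{equation}

\begin{lemma}\label{curve}
The first statement of Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
Let $t_*:=2R\log\Lambda$, $\eps:=2t_*^{3/5}$ and $\zeta:=R^{-1/4}$. If $X_y(t_*)=0$ for all~$y$, then
\[
     V^\tau(t-\eps)\ \le\ L_t\ \le\ V^\tau(t+\eps),\qquad t\le t_*,
\]
and the same is true if only the clusters with indices less than~$j$ are retained. These are the only clusters present before
time~$\tau_j$. Hence, for $t\le\tau_j\wedge t_*$ and large~$N$,
\[
    \rho\,\Bigl|\int_0^t\{L_r-V^\tau(r)\}\,dr\Bigr|\ \le\ \rho\eps j\nu(2t_*)^d\ \le\ jR^{-1/3}.
\]
Since $\sup_jj/\Gamma_j$ is finite, with a distribution not depending on~$N$, the right hand side is at most $\zeta\Gamma_j$ for
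all $j\ge1$, with probability tending to one.

Let $\sigma^\pm$ be the times of the idealized processes with rates $\rho/(1\mp\zeta)$, built from the same $\Gamma_j$ and~$P_j$. The
volume $V^\sigma$ decreases when the times are increased. So induction on~$j$ gives
$\sigma_j^+\wedge t_*\le\tau_j\wedge t_*\le\sigma_j^-\wedge t_*$, and therefore
\[
     V^{\sigma^-}(t-\eps)\ \le\ L_t\ \le\ V^{\sigma^+}(t+\eps),\qquad t\le t_*-\eps .
\]
Now apply \eqref{BR} to both processes, with shifts~$U^\pm$. Since $\lambda\eps\to0$ and $\zeta\lambda t_*\to0$,
\[
   \ell(\lambda t-\log\Lambda+U^-)-o_P(1)\ \le\ L_t/L\ \le\ \ell(\lambda t-\log\Lambda+U^+)+o_P(1),
\]
uniformly in $t\le t_*-\eps$. This extends to all~$t$ by monotonicity, because the lower bound at $t_*-\eps$ tends to one.
Taking $t=R\log\Lambda$ shows that $\ell(U^-)\le\ell(U^+)+o_P(1)$. These two bounded variables have the same limiting mean, so their
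difference tends to zero in probability. As $\ell$ is strictly increasing and the $U^\pm$ are tight, so does $U^+-U^-$. Take $U_N:=U^+$.
\end{proof}

\subsection{From long time intervals to short ones}

Call $V$ a \emph{Kneser function} if $V(r)=\int_0^rz^{d-1}\chi(z)\,dz$, with $\chi$ bounded, non-negative and non-increasing. For a
set $A$ of sites, let $V_A(r)$ be the volume of $\{x\in\cC\colon\|x-A\|\le r\}$. This is a Kneser function, by Lemma~\ref{kneser}
in the Appendix. Let
\[
      A^r\ :=\ \{x\colon D(x,A)\le r\},\qquad m_A(r)\ :=\ \ex|A^r|,
\]
so that $(A^r,\,r\ge0)$ is the process started from~$A$, without long range transmissions.

Let $A_0$ consist of the sites of $A$ that have a neighbour outside~$A$. If $x\notin A$, then $D(x,A)=D(x,A_0)$. Also
$\|x-A_0\|\le\|x-A\|+C$, as is seen by following a lattice path close to a shortest segment from $x$ to~$A$. Replacing sites by
unit cubes, it follows that, for large $s$ and $s/2\le r\le2s$,
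\begin{equation}\label{compare}
    V_A(r-2s^{3/5})-\sum_{y\in A_0}X_y(s)\ \le\ |A^r|\ \le\ V_A(r+2s^{3/5})+\sum_{y\in A_0}X_y(s).
\end{equation}

To study slopes over intervals of length~$w$, we look back a time~$s(w)$, where
\[
    \eta(w):=\max\{w^{-1/4},(w/R)^{1/5}\},\qquad s(w):=w/\eta(w).
\]
Note that $s(w)^{3/5}\le\eta(w)w$. Also $s(2w)\ge2^{4/5}s(w)$, so that
\begin{equation}\label{ranges}
     3s(w)+2w\ \le\ 2s(2w)\qquad\mbox{if }\eta(w)\le1/20 .
\end{equation}
For a non-decreasing function~$f$, put $\Delta_f(r,w):=\{f(r+w)-f(r)\}/w$. Let $\Phi_f^+(t,w)$ and $\Phi_f^-(t,w)$ be the
supremum and the infimum of $\Delta_f(r,w)$ over $|r-t|\le2s(w)$. The subscript $L$ refers to the function $f(r)=L_r$.

\begin{lemma}\label{halve}
Let $\eta=\eta(w)\le1/20$ and $s=s(w)$, and let $E:=C_1\eta w\{\Phi_f^+(t,2w)+S\}$. Suppose that, for each $u$ with $|u-t|\le3s$, there is a
Kneser function $V$ such that
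\begin{equation}\label{hyp}
     V(r-3\eta w)-E\ \le\ f(u+r)\ \le\ V(r+3\eta w)+E,\qquad s/2\le r\le3s/2 .
\end{equation}
Then, with $C$ depending only on $d$ and~$C_1$,
\[
     \pm\{\Phi_f^\pm(t,w)-\Phi_f^\pm(t,2w)\}\ \le\ C\eta\,\{\Phi_f^+(t,2w)+S\}.
\]
\end{lemma}

\begin{proof}
Let $|r-t|\le2s$, and take $u:=r-s$ and $\eps:=3\eta w$. Since $\chi$ is non-increasing, \eqref{hyp} gives
\begin{align*}
   f(r+w)-f(r)&\ \le\ (w+2\eps)(s+2w)^{d-1}\chi(s-\eps)+2E,\\
   f(r)-f(r-2w)&\ \ge\ (2w-2\eps)(s-2w)^{d-1}\chi(s-\eps)-2E.
\end{align*}
As $w/s=\eta$, it follows that $\Delta_f(r,w)\le(1+C\eta)\Delta_f(r-2w,2w)+CE/w$. In the same way,
\begin{align*}
   f(r+w)-f(r)&\ \ge\ (w-2\eps)s^{d-1}\chi(s+w-\eps)-2E,\\
   f(r+3w)-f(r+w)&\ \le\ (2w+2\eps)(s+4w)^{d-1}\chi(s+w-\eps)+2E,
\end{align*}
so that $\Delta_f(r,w)\ge(1-C\eta)\Delta_f(r+w,2w)-CE/w$. By \eqref{ranges}, both $r-2w$ and $r+w$ are within $2s(2w)$ of~$t$.
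\end{proof}

Now fix a small $\delta>0$, unrelated to the constant of Section~\ref{moving}. Constants $C$ do not depend on~$\delta$, but the
terms $o(\cdot)$ and the negligible probabilities may. Let $w_2:=\delta R$. Choose $w_0$ and $w_1$ of the form $2^{-j}w_2$, with
\[
     \delta^{-4/5}\le w_0<2\delta^{-4/5},\qquad R^{1/(8d+8)}\le w_1<2R^{1/(8d+8)},
\]
and put $t_1:=w_1^2$, so that $t_1^{d+1}\le CR^{1/4}$. The sum of $\eta(w)$ over the dyadic scales from $w_0$ to~$w_2$ is at most
$C\delta^{1/5}$. So, if $w'<w''$ are two of these scales, and if \eqref{hyp} holds for $w=w',2w',\ldots,w''/2$, then iterating
Lemma~\ref{halve} gives
\begin{equation}\label{iterate}
     \pm\{\Phi_f^\pm(t,w')-\Phi_f^\pm(t,w'')\}\ \le\ C\delta^{1/5}\{\Phi_f^+(t,w'')+S\}.
\end{equation}

\begin{lemma}\label{descent}
{\rm(i)} With overwhelming probability, \eqref{iterate} holds for $f(r)=L_r$ and $(w',w'')=(w_1,w_2)$, for all $t\le N^2+R$.

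{\rm(ii)} For every set $A$ of sites, \eqref{iterate} holds for $f=m_A$, $(w',w'')=(w_0,w_1)$ and $t=t_1$.
\end{lemma}

\begin{proof}
(i) Suppose that \eqref{basic} holds, and that $X_y(s(w))=0$ for all $y$ and all dyadic scales $w$ from $w_1$ to~$w_2$. Let
$A:=\cL_u$. From \eqref{construction}, $A^r\subset\cL_{u+r}$. Conversely, suppose that $x\notin A$ is reached by time $u+r$ from a
cluster with $\tau_j\le u$. The first site $z$ outside~$A$ on the geodesic is reached after time~$u$. So $D(z,x)\le r$, and
$x\in A^{r+\log^2N}$.

The number of clusters started in $(u,u+2s]$ is at most $CL/R^d$. If $\rho>0$, this follows from~\eqref{basic}, because
$\rho LR\asymp L/R^d$ is a positive power of~$N$; if $\rho=0$, there is only one cluster. Each of these clusters has at most $Cs^d$ sites
at time $u+2s$. Together, they contribute at most
\[
       CL(s/R)^d\ \le\ CL(w/R)^{8/5}\ \le\ C\eta wS
\]
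sites. Thus \eqref{compare} implies \eqref{hyp}, with $V=V_A$.

(ii) Each jump of $A^r$ changes $|\partial A^r|$ by at most~$2d$, and $m_A'(r)=\ex|\partial A^r|$. Hence $|m_A''|\le2d\,m_A'$. So, if
$|u-t_1|\le3s$, then \eqref{ranges} gives
\[
      \ex|\partial A^u|\ \le\ e^{2d}\{m_A(u)-m_A(u-1)\}\ \le\ Cw\,\Phi^+_{m_A}(t_1,2w).
\]
By the Markov property, the growth after time~$u$ can be generated from $A^u$ by using new, independent weights. Apply \eqref{compare} to
$A^u$ with these weights, and take expectations. The function $V:=\ex V_{A^u}$ is a Kneser function, and the error term is at most
$C\exp\{-cs^{1/10}\}\,\ex|\partial A^u|$. This gives~\eqref{hyp}.
\end{proof}

\begin{lemma}\label{concentration}
Fix $u\le N^2$, and let $A:=\cL_u$. Then w.o.p.
\[
      \sup_{0\le r\le2t_1}|L_{u+r}-m_A(r)|\ \le\ SR^{-1/5}.
\]
\end{lemma}

\begin{proof}
Let $\cX:=\{x\notin A\colon\|x-A\|\le3t_1\}$. If $X_y(2t_1)=0$ for all~$y$, then $\cX\subset\cL_{u+4t_1}\setminus\cL_u$. Since
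$\Phi_L^+(t,w_2)\le S/\delta$ trivially, Lemma~\ref{descent}(i) shows that $|\cX|\le Ct_1S/\delta$ w.o.p. This last event is determined by~$A$.

Condition on such an~$A$, and generate the future with new weights. With overwhelming probability, the clusters started in $(u,u+2t_1]$
together have at most
\[
     Ct_1^d(\rho Lt_1+\log^2N)\ \le\ CR^{1/4}(SR^{-d}+\log^2N)\ =\ o(SR^{-1/5})
\]
sites at time $u+2t_1$. So it is enough to compare $|A^r|$ with its mean.

For $x\in\cX$, let $Y_x(r)$ be the indicator that $x$ is joined to~$A$ by a path of weight at most~$r$ that stays within distance
$4t_1$ of~$x$. By Lemma~\ref{shape}, w.o.p.\ $|A^r|=|A|+\sum_{x\in\cX}Y_x(r)$ for all $r\le2t_1$, and so the means of the two sides
differ negligibly. Divide $\cX$ into at most $Ct_1^d$ classes, each consisting of sites more than $8t_1$ apart. Within a class, the
$Y_x(r)$ are independent. By Hoeffding's inequality, w.o.p.\ $\sum_xY_x(r)$ differs from its mean by at most
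\[
      Ct_1^d|\cX|^{1/2}\log N\ =\ O(R^{1/4}S^{1/2})\ =\ o(SR^{-1/5}).
\]
Apply this for all $r$ in a grid of mesh $1/L$, and use monotonicity and $m_A'\le dL$ for the values in between.
\end{proof}

\subsection{The main theorems}

We can now bound the incidence in terms of macroscopic slopes. Let $\Psi^+(t)$ and $\Psi^-(t)$ be the supremum and the infimum of
$\Delta_L(r,\delta R)$ over $|r-t|\le\delta^{1/2}R$.

\begin{theorem}\label{tauber}
There is a constant $C$ such that, for each sufficiently small $\delta>0$, w.o.p., for all $t\ge0$,
\[
     \Psi^-(t)-C\delta^{1/5}\{\Psi^+(t)+S\}\ \le\ I_t\ \le\ \Psi^+(t)+C\delta^{1/5}\{\Psi^+(t)+S\}.
\]
\end{theorem}

\begin{proof}
Choose $h\in[\delta^{1/5}/2,\delta^{1/5}]$ so that $w_0/h$ is an integer, and fix $t\in h\Z\cap[0,N^2]$. Say that a number is
\emph{in range} if it lies within $C\delta^{1/5}\{\Phi_L^+(t,w_2)+S\}$ of the interval $[\Phi_L^-(t,w_2),\Phi_L^+(t,w_2)]$. The constant
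$C$ may increase from one step to the next. All the statements that follow hold w.o.p.

By Lemma~\ref{descent}(i), the quantities $\Phi_L^\pm(t,w_1)$ are in range. Let $A:=\cL_{t-t_1}$ and $m:=m_A$. By
Lemma~\ref{concentration}, the $\Phi_m^\pm(t_1,w_1)$ are in range, and hence, by Lemma~\ref{descent}(ii), so are the $\Phi_m^\pm(t_1,w_0)$.

We next pass from $w_0$ to~$h$; if $A=\emptyset$, then $m=0$ and this step is trivial. We have
\[
      h\,\Delta_m(r,h)\ =\ \sum_x\pr[r<D(x,A)\le r+h],
\]
where $A$ is regarded as fixed. For $r\ge3t_1/4$, the sites with $\|x-A\|<t_1/2$ make a negligible contribution, by Lemma~\ref{shape}. The
other sites are at graph distance at least $ct_1$ from~$A$, which is a positive power of~$N$. Apply Theorem~\ref{shift} to each of them
$\lceil w_0\rceil$ times, with $\theta=\theta(\delta)$ so small that $e^{\theta\lceil w_0\rceil}\le1+\delta^{1/5}$, and with $p$ large. This gives
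\[
      \Delta_m(r+z,h)\ \le\ (1+\delta^{1/5})\Delta_m(r,h)+o(1),\qquad r\ge3t_1/4,\quad 0\le z\le w_0 .
\]
Averaging over multiples $z$ of~$h$, we obtain
\[
    \frac{\Delta_m(t_1,w_0)}{1+\delta^{1/5}}-o(1)\ \le\ \Delta_m(t_1,h)\ \le\ (1+\delta^{1/5})\Delta_m(t_1-w_0,w_0)+o(1).
\]
Thus $\Delta_m(t_1,h)$ is in range and, by Lemma~\ref{concentration} again, so is $\Delta_L(t,h)$.

Finally, we can write $L_r=1+Z(\int_0^rI_{r'}\,dr')$, for a unit rate Poisson process~$Z$. By Chernoff bounds, $Z(2L)\ge L$, and
\[
     |Z(y)-Z(x)-(y-x)|\ \le\ \{Z(y)-Z(x)\}^{2/3}+N^{1/2},\qquad 0\le x\le y\le2L .
\]
Since $S\ge N$, it follows that the average of the incidence over $[t,t+h]$ is $\Delta_L(t,h)+o(S)$. Each jump changes the incidence by at most
$2d+1$, so it varies by at most $(2d+1)h\Delta_L(t,h)$ on this interval. Hence $I_{t'}$ is in range for all $t'\in[t,t+h]$.

For such $t'$, we have $\Psi^-(t')\le\Phi_L^-(t,w_2)$ and $\Phi_L^+(t,w_2)\le\Psi^+(t')$, because
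$2s(w_2)+h\le2\delta^{4/5}R+1\le\delta^{1/2}R$. A union bound over~$t$ proves the theorem up to time~$N^2$. After that time,
$I_t=\Psi^\pm(t)=0$, by~\eqref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first statement is Lemma~\ref{curve}. Since $\ell''$ is bounded and $S=\lambda L$, it implies that, for fixed~$\delta$,
\[
      \sup_{t\ge0}\bigl|\Psi^\pm(t)/S-\ell'(\lambda t-\log\Lambda+U_N)\bigr|\ \le\ C\delta^{1/2}+o_P(1).
\]
As $\ell'$ is bounded, Theorem~\ref{tauber} shows that the second supremum in Theorem~\ref{main} is at most $C\delta^{1/5}+o_P(1)$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eden}]
Choose $c>0$ so that $4c\cK\subset[-1/4,1/4]^d$. For each~$N$, give the edges of the torus that lie inside $(-N/2,N/2)^d$ the same weights as
in~$\Z^d$, and take $\rho=0$, so that $S=N^{d-1}$. By the shape theorem, a.s.\ for all large~$N$, we have $\cL_t=B_t$ and $I_t=|\partial B_t|$ for
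$t\le3cN$, and $L_t=\nu t^d+o(N^d)$ uniformly in this range. Hence, for small fixed~$\delta$,
\[
     \sup_{cN\le t\le2cN}|\Psi^\pm(t)-d\nu t^{d-1}|\ \le\ \{C\delta^{1/2}+o(1)\}N^{d-1}\qquad\mbox{a.s.}
\]
By the Borel--Cantelli lemma, the conclusion of Theorem~\ref{tauber} holds a.s.\ for all large~$N$. So
$\limsup_{t\to\infty}\bigl|t^{1-d}|\partial B_t|-d\nu\bigr|\le C\delta^{1/5}$ a.s., and $\delta$ is arbitrary. The statement about the Eden cluster,
which is the jump chain of~$(B_t)$, follows because $|B_t|\sim\nu t^d$.
\end{proof}

\section*{Appendix}
\setcounter{section}{4}\setcounter{equation}{0}\setcounter{theorem}{0}

Two geometric facts were used in Section~\ref{local}. The first transfers the known rate of convergence in the shape theorem to the torus.
On~$\Z^d$, with exponential weights, there are positive constants $c$ and~$C$ such that, for all $x\ne0$ and $z\ge0$,
\begin{equation}\label{KA}
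\begin{gathered}
    \pr\bigl[|D(0,x)-\ex D(0,x)|\ge z\|x\|^{1/2}\bigr]\ \le\ Ce^{-cz},\\
    \|x\|\ \le\ \ex D(0,x)\ \le\ \|x\|+C\|x\|^{1/2}\log(2+\|x\|).
\end{gathered}
\end{equation}
The first bound goes back to Kesten~(1993), and is contained, for all $z\ge0$, in the main theorem of Damron, Hanson \& Sosoe~(2014). The second is
due to Alexander~(1997).

\begin{lemma}\label{shape}
There are positive constants $c$ and $C$ such that, for any site $y$ of the torus and any $C\le s\le cN$, we have $\ex X_y(s)\le C\exp\{-cs^{1/10}\}$. The
same bound holds for the probability that some path from~$y$ of weight at most $3s$ reaches a site at distance more than $4s$ from~$y$.
\end{lemma}

\begin{proof}
Take $y=0$, and use the same weights on the torus and on~$\Z^d$ within distance $5cN$ of the origin, with $c$ small. Let $G_s$ be the event that, on~$\Z^d$,
$\bigl|D(0,x)-\|x\|\bigr|\le s^{3/5}$ whenever $\|x\|\le5s$. By \eqref{KA}, $G_s$ fails with probability at most $C\exp\{-cs^{1/10}\}$. On~$G_s$, in either graph, a
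path from~$0$ has accumulated weight more than $3s$ when it first goes beyond distance~$4s$. So $D(0,\cdot)\wedge3s$ is the same in the two graphs, and $X_0(s)=0$.

Moreover, $X_0(s)\le C(2^js)^d$ on $G_{2^js}$, as long as $2^js\le cN$, and $X_0(s)\le N^d$ always. Summing over~$j$ gives the bound on the mean, after
changing the constants.
\end{proof}

The second is the property of parallel volumes found by Kneser~(1951); see also Stach\'o~(1976). We include the short proof, since our norm need not
be strictly convex and our space is a torus.

\begin{lemma}\label{kneser}
For every set $A$ of sites, $V_A$ is a Kneser function.
\end{lemma}

\begin{proof}
We may suppose that $A\neq\emptyset$. Lift $A$ to a periodic subset of~$\Z^d$. Assign each $x\in\re^d$ to the lexicographically first of its nearest points in
this set, and let $\Omega_a$ be the cell of points assigned to~$a$. Suppose that $x\in\Omega_a$, and that $y$ lies on the segment from $a$ to~$x$. For any
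other point $a'$ of the set,
\[
      \|y-a'\|\ \ge\ \|x-a'\|-\|x-y\|\ \ge\ \|x-a\|-\|x-y\|\ =\ \|y-a\|,
\]
and the second inequality is strict if $a'$ precedes~$a$. So $\Omega_a$ is star-shaped about~$a$. The cells are periodic, and thus $V_A(r)$ is the sum, over one
lift $a$ of each site of~$A$, of the volume of $\Omega_a\cap(a+r\cK)$. In polar coordinates, with $\varsigma$ the cone measure on the boundary of~$\cK$, this volume is
\[
      \int_0^rz^{d-1}\,\varsigma\{e\colon a+ze\in\Omega_a\}\,dz .
\]
The measure in the integrand is non-increasing in~$z$, because $\Omega_a$ is star-shaped.
\end{proof}

\end{document}
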